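# THE SIZES OF MAXIMAL REGULAR DESIGNS OF EVEN RESOLUTION

Claude

*Autonomous unpublished manuscript*

A maximal two-level regular design of resolution IV with $N$ runs and $n>N/4$ factors is known to exist only for certain values of $n$ of the form $N/4+2^j$. This paper treats $n<N/4$. We show that, for each $\varepsilon>0$ and all large $N=2^k$, every integer $n$ with $(1+\varepsilon)\sqrt{2N}\le n<N/4$ occurs. Counting excludes $n<\sqrt{2N}-1$, so the smallest maximal designs, or complete caps of $\mathrm{PG}(k-1,2)$, have size $(1+o(1))\sqrt{2N}$. We also bound the largest designs with more than two levels. For any fixed number of levels $s\ge3$, a regular design of resolution $2t+2$ has $O(N^{\gamma})$ factors for some $\gamma<1/t$. Rao's bound, or equivalently the Hamming bound for linear codes, therefore has the wrong exponent at every even resolution.

*AMS subject classifications.* 62K15, 51E22, 94B65.

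*Key words and phrases.* Complete cap, doubling, maximal design, polynomial method, regular fractional factorial design, resolution.

**1. Introduction.** Regular fractional factorial designs are usually selected first by resolution, the length of the shortest defining word, and then by a finer criterion such as minimum aberration (MA). A regular design of resolution at least $R$ is *maximal* if no factor can be added to it, at the same run size, without creating a word of length less than $R$. Since every design of resolution at least $R$ extends to a maximal one, the maximal designs are the natural starting points in a search for good designs. We write $N$ for the run size and $n$ for the number of factors.

For two-level designs of resolution IV this approach has worked well. Davydov and Tombak (1989) proved that the maximal designs with $N=2^k$ and $n>N/4$ have exactly the sizes

$$
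n=N/4+2^j,\qquad j=0,1,\dots,k-4\ \text{ or }\ j=k-2; \tag{1}
$$

see also Bruen, Haddad and Wehlau (1998) and Bruen and Wehlau (1999). Chen and Cheng (2006) brought this classification into design theory. Chen and Cheng (2009) and Xu and Cheng (2008) then obtained MA designs by deleting factors from the maximal designs with $N/2$ and $5N/16$ factors.

Much less is known below $N/4$. A maximal design is second order saturated [Block and Mee (2003)], which means that each alias set contains a main effect or a two-factor interaction. Hence

$$
1+n+\binom n2\ge N, \tag{2}
$$

and so $n\ge\sqrt{2N}-1$. The smallest known general constructions, due to Gabidulin, Davydov and Tombak (1991), exceed this bound by about 33% for even $k$ and 44% for odd $k$. Many further sizes were constructed by Davydov, Faina and Pambianco (2005). Even if words of length three are allowed, the best published constructions miss (2) by a constant factor [Davydov, Marcugini, Pambianco and Wu (2026)].

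The size of the largest maximal design is the packing problem of Bose (1947). The bound of Rao (1947) gives $n=O(N^{1/t})$ for both resolution $2t+1$ and resolution $2t+2$. With two levels, this order is attained by BCH codes and their foldovers. With more levels, resolution V designs with order $N^{1/2}$ factors are known for three and four levels; see Dumer (1995) and Yekhanin and Dumer (2004) for these and other constructions. For resolution IV, the cap set theorem of Ellenberg and Gijswijt (2017), which builds on Croot, Lev and Pach (2017), lowers Rao's exponent. For higher resolutions the upper bounds known to us retain the exponent $1/t$ [see, e.g., Tait and Won (2021)].

This article addresses both ends of the range. Section 2 constructs small second order saturated designs and gives a general method for converting them into maximal designs of resolution IV with a prescribed number of factors. In Section 3 we deduce that all sizes from $(1+o(1))\sqrt{2N}$ to $N/4-1$ occur (Theorem 2). In Section 4 we lower Rao's exponent for every even resolution and every number of levels greater than two (Theorem 3). The two longer proofs are in the Appendix.

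**2. Some geometric tools and results.** Let $V_k$ be the $k$-dimensional vector space over $\mathrm{GF}(2)$. A two-level regular design with $2^k$ runs and resolution at least III is identified with a spanning set $T$ of nonzero vectors of $V_k$, one for each factor. Its defining words are the nonempty subsets of $T$ with zero sum. We write $X+Y=\{x+y:x\in X,\ y\in Y\}$, so $0\in X+X$ for nonempty $X$.

A set $T$ of nonzero vectors in a binary space $G$ is a *cap* if $T\cap(T+T)=\varnothing$. It is *saturating* if $T\cup(T+T)=G$. A saturating cap is called *complete*. A vector can be added to a cap $T$ exactly when it lies outside $T\cup(T+T)$. Thus the complete caps are the maximal designs of resolution at least IV.

We first disregard words of length three.

LEMMA 1. *For each $\varepsilon>0$ there are binary spaces $G$ of arbitrarily large even dimension, and of arbitrarily large odd dimension, that contain a saturating set with at most $(1+\varepsilon)\sqrt{2|G|}$ points.*

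The next theorem removes the words of length three at negligible relative cost. It also gives exact control of the number of factors.

THEOREM 1. *Let $S$ be a saturating set of $b$ points in a binary space $G$, and let $f$ be an integer with $162\sqrt b\le f\le b$. There is an $r_0$ such that, for all $r\ge r_0$, all $i\ge0$ and every integer $n$ with*

$$
(b+4f-1)2^{r+i}\le n\le(b+4f)2^{r+i},
$$

*there is a maximal design of resolution* IV *with $n$ factors and $|G|2^{2r+i}$ runs.*

Lemma 1 and Theorem 1 are proved in the Appendix. Both proofs use the device, due to Davydov (1990), of replacing points by lines of distinct slopes over an extension field. What we add is that certain slopes are deliberately made equal.

The exact control comes from a small configuration. Let $B$ be a basis of a binary space $W$. Call $I\subseteq W$ a *cell* if

$$
(I+I)\cap B=\varnothing\quad\text{and}\quad I\cup(I+B)=W. \tag{3}
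$$

Translations of $W$ and permutations of $B$ take cells to cells. When $\dim W=4$, the following sets, written in coordinates relative to $B$, are cells:

$$
\begin{aligned}
I_4&=\{0000,1110,1001,0111\},& I_4'&=\{0000,1101,0110,1011\},\\
I_5&=\{1000,0100,0010,0001,1111\},& I_8&=\{\text{vectors of even weight}\}.
\end{aligned}
$$

LEMMA 2. *Let $\dim W=4$.*

(i) *$W=B\cup(I_8+I_8)\cup(I_5+I_5)$. The same holds with $I_5+I_5$ replaced by $(I_4+I_4)\cup(I_4'+I_4')$.*

(ii) *For each $w\in W$ and $j,j'\in\{4,5\}$, there are cells $I,I'$ of sizes $j,j'$, both containing $0$, such that $w\in I+I'$.*

PROOF. In (i), the first two sets contain the vectors of weight other than three, and the remaining sets contain those of weight three.

For (ii), let $X$ consist of the 11 vectors of weight 0, 2 or 3. Both $I_4+I_4$ and $I_5+I_5$ contain vectors of each of these weights. After translating and permuting, every $x\in X$ therefore lies with $0$ in a cell of either size. Finally, $X+X=W$ because $|X|>|W|/2$. □

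**3. Maximal two-level designs of resolution IV.** Theorem 1 will cover all sizes up to a small multiple of $N$. The larger sizes come from a simpler construction, close in spirit to those of Bruen and Wehlau (1999) and Davydov, Faina and Pambianco (2005).

LEMMA 3. *Suppose that some binary space $G$ contains a complete cap $T$ with $|T|=\alpha|G|$. For all large $N=2^k$, there are $N$-run maximal designs of resolution* IV *of every size $n$ with*

$$
\alpha N/4+11\le n\le\alpha N/2-2,
$$

*and also of size $N/4-1$.*

PROOF. Write $V_k=G\times Y\times W$ with $\dim W=4$, and put $u=|T||Y|=\alpha N/16$. Given a cell $I_x\subseteq W$ for each $x\in T\times Y$, let

$$
T'=(\{0\}\times B)\cup\bigcup_{x\in T\times Y}(\{x\}\times I_x).
$$

Since $T\times Y$ and $B$ are caps, (3) shows that $T'$ is a cap. It also shows that $T'\cup(T'+T')$ contains $T\times Y\times W$.

Put $\Delta=8u+4-n$, so that $6\le\Delta\le4u-7$. Write $\Delta=3j_5+4j_4$ with $0\le j_5\le3$ and $j_4\ge0$. Then $j_4+j_5<u$, and $j_4\ge2$ if $j_5=0$. Use $j_4$ cells of size four, $j_5$ copies of $I_5$, and $I_8$ for the rest, including both $I_4$ and $I_4'$ when $j_5=0$. Now $|T'|=n$, and $T'\cup(T'+T')$ contains $\{0\}\times W$ by Lemma 2(i).

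These properties survive if we translate the cells independently and uniformly at random. Each vector not yet considered has the form $(z,w)$, where $z$ is a nonzero element of $(T+T)\times Y$. There are at least $|Y|/2$ disjoint pairs $\{x,x'\}\subseteq T\times Y$ with sum $z$. For each of them, $w\in I_x+I_{x'}$ with probability at least $1/16$. So $T'$ fails to be complete with probability at most $N(15/16)^{|Y|/2}$, which is less than one for large $N$. The cell $I_8$ gives words of length four, so the resolution is exactly IV.

For $n=N/4-1$, take $G=V_1$, $T=\{1\}$ and $\dim W=3$. Use the cell $\{000,111\}$ twice and the cell of even-weight vectors $N/16-2$ times. The same argument applies. □

We can now state our first main result.

THEOREM 2. *For each $\varepsilon>0$ and all sufficiently large $N=2^k$, there is an $N$-run maximal two-level regular design of resolution* IV *with exactly $n$ factors whenever*

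$$
(1+\varepsilon)\sqrt{2N}\le n<N/4.
$$

PROOF. We may assume $\varepsilon\le1$. By Lemma 1, choose a large space $G$ and a saturating set $S$ with $|S|\le(1+\varepsilon/2)\sigma$, where $\sigma=\sqrt{2|G|}$. By (2), $|S|\ge\sigma-1$. Put $f=\lceil162\sqrt{3\sigma}\,\rceil$. Since $G$ is large, we have $f\le|S|$ and $4f\le\varepsilon\sigma/2$.

A saturating set stays saturating when nonzero points are added. Theorem 1 therefore applies to each of the finitely many $b$ with $|S|\le b\le3\sigma$. For large $r$ and all $i\ge0$, it gives every size from $(1+\varepsilon)\sigma2^{r+i}$ to $3\sigma2^{r+i}$.

Do this once for each parity of $\dim G$. We obtain a power of two $N_0$ such that, whenever $i\geq 0$ and $N/2^i\ge N_0$, all sizes in the interval

$$
\bigl[(1+\varepsilon)2^{i/2}\sqrt{2N},\ \ 3\cdot2^{i/2}\sqrt{2N}\bigr]
$$

occur with $N$ runs. Consecutive intervals overlap because $\sqrt2(1+\varepsilon)<3$. Hence all sizes from $(1+\varepsilon)\sqrt{2N}$ to $\delta N$ occur, where $\delta=3\sqrt{2/N_0}$ does not depend on $N$.

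Next consider the open intervals $(\alpha/4,\alpha/2)$, where $\alpha$ runs through the densities of complete caps. The densities $1/2$ and $5/16$ give intervals that cover $(5/64,1/4)$. By Lemma 3, each dyadic rational in a covered interval is itself the density of a complete cap. So if $(x,1/4)$ is covered and $x<1/8$, then $(x/4,1/4)$ is covered as well. Thus the intervals cover $(0,1/4)$.

By compactness and Lemma 3, all sizes from $\delta N$ to $3N/16$ occur for large $N$. Lemma 3 with $\alpha=1/2$ supplies the sizes from $3N/16$ to $N/4-1$. □

Together, (1), (2) and Theorem 2 decide the existence of a maximal design for every $n$, except for $n=N/4$ and for $o(\sqrt N)$ values near $\sqrt{2N}$. They also give the following corollary. A two-factor interaction is *clear* if it is aliased with no main effect and no other two-factor interaction.

COROLLARY 1. *The smallest $N$-run maximal two-level design of resolution* IV *has $(1+o(1))\sqrt{2N}$ factors. All but a proportion $o(1)$ of its two-factor interactions are clear.*

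PROOF. The first statement follows from (2) and Theorem 2. The two-factor interactions are distributed over $N-1-n$ alias sets, each of which receives at least one. So at least $2(N-1-n)-\binom n2$ of these sets receive exactly one, and this number is $(1-o(1))\binom n2$. □

In the language of coding theory, there are quasi-perfect binary linear codes of minimum distance four whose covering density tends to one. Table 1 compares this with earlier constructions.

TABLE 1
*Limiting values of $n/\sqrt{2N}$ for second order saturated designs with $N=2^k$*

| Construction | Resolution | $k$ even | $k$ odd |
|---|---|---|---|
| Gabidulin et al. (1991) | IV | 1.326 | 1.438 |
| Davydov et al. (2026), $k$ even; Gabidulin et al. (1991), $k$ odd | III | 1.127 | 1.250 |
| Corollary 1 | IV | 1 | 1 |
| Lower bound (2) | any | 1 | 1 |

The run sizes needed in our proofs are far beyond the practical range. The designs also have many words of length four. In particular, Corollary 1 does not determine the largest two-level design of resolution V or VI.

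**4. An upper bound for designs with more than two levels.** Here we take regularity in a wide sense. The levels of each factor form an abelian group $L$ of order $s$, and a regular design is a subgroup $D\subseteq L^n$ of order $N$. It has resolution at least $R$ if $n\ge R-1$ and its projection on any $R-1$ factors is onto. This includes the usual $s^{n-m}$ designs over $\mathrm{GF}(s)$. It also includes the designs with $4,8,\dots$ levels formed by grouping the columns of a two-level design.

Say that $L$ is *of type $p$* if $p$ is an odd prime dividing $s$, or if $p=2$ and $L$ contains $\mathbb Z_2\times\mathbb Z_2$. Only the cyclic 2-groups have no type. For $0<\delta\le1/2$ and $t\ge1$, define

$$
h_p(\delta)=\inf_{0<x\le1}\log_p\frac{1+x+\dots+x^{p-1}}{x^{(p-1)\delta}},
$$

$$
\gamma(p,t)=\inf_{0<\delta\le1/2}\max\Bigl\{h_p(\delta),\ \frac1t\,h_p\Bigl(\frac{1-\delta}2\Bigr)\Bigr\}. \tag{4}
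$$

Taking $x=\delta$ shows that $h_p(\delta)\to0$ as $\delta\to0$. For $\delta<1/2$, the expression being minimized in $h_p(\delta)$ equals one at $x=1$ and has positive derivative there, so $h_p(\delta)<1$. A small $\delta$ in (4) therefore gives

$$
\gamma(p,t)<1/t.
$$

THEOREM 3. *Let $D\subseteq L^n$ be a regular design with $N$ runs, $s\ge3$ levels and resolution at least $2t+2$. If $L$ is of type $p$, then*

$$
n\le4tN^{\gamma(p,t)}.
$$

*If $L$ is a cyclic 2-group, then $\binom nt\le\sqrt N$.*

For $t=1$, the first statement is the theorem of Ellenberg and Gijswijt (2017), in the three-colored form of Blasiak et al. (2017). We follow their argument, which rests on the rank estimate of Croot, Lev and Pach (2017). The additional observation is that a high resolution lets one polynomial produce a diagonal matrix of order about $n^t$ instead of $n$. For $t=2$, related results on Sidon sets that avoid an equation in five variables, with savings smaller than a power, were obtained by Conlon, Fox, Sudakov and Zhao (2021) and Jing, Pohoata and Xu (2026). The step from $t=1$ is short and may have been noticed independently in work on such equations, but we know of no published statement of Theorem 3 for $t\ge2$.

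PROOF. Write the character group $\widehat D$ additively; it has order $N$. The characters that depend only on factor $i$ form a subgroup $L_i\cong L$. The resolution hypothesis says that the sum of any $2t+1$ of these subgroups is direct. Let $\widehat D[j]=\{x\in\widehat D:jx=0\}$.

If $L$ is a cyclic 2-group, choose $a_i\in L_i$ of order four. The elements $2a_i$ lie in $2\widehat D[4]$. This subgroup of $\widehat D[2]$ is isomorphic to $\widehat D[4]/\widehat D[2]$, so its order is at most $\sqrt N$. The sums of $t$ distinct elements $2a_i$ are all different, and hence $\binom nt\le\sqrt N$.

Now let $L$ be of type $p$, and identify $\widehat D[p]$ with $\mathrm{GF}(p)^k$, where $p^k\le N$. In each $L_i$ choose elements $u_i,v_i$ of order $p$ such that $w_i=u_i+v_i\ne0$. Take disjoint sets of factors $J_1,\dots,J_t$, each of size $n_0=\lfloor n/t\rfloor$. For $\mathbf i,\mathbf j\in J_1\times\dots\times J_t$, put

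$$
x_{\mathbf i}=u_{i_1}+u_{i_2}+\dots+u_{i_t},\qquad
y_{\mathbf j}=v_{j_1}-u_{j_2}-\dots-u_{j_t}.
$$

Suppose that $x_{\mathbf i}+y_{\mathbf j}-w_l=0$ with $l\in J_1$. This relation involves at most $2t+1$ factors and all its terms are nonzero, so no factor can appear in it exactly once. It follows that, for $l\in J_1$,

$$
x_{\mathbf i}+y_{\mathbf j}=w_l\quad\text{if and only if}\quad\mathbf i=\mathbf j\ \text{ and }\ l=i_1. \tag{5}
$$

Each function $\mathrm{GF}(p)^k\to\mathrm{GF}(p)$ is a unique combination of monomials with all exponents less than $p$. Let $\mu(\delta)$ count these monomials of degree at most $\delta(p-1)k$. For $0<x\le1$ we have $\mu(\delta)x^{\delta(p-1)k}\le(1+x+\dots+x^{p-1})^k$. Hence $\mu(\delta)\le N^{h_p(\delta)}$. By symmetry, $\mu(\delta)$ also counts the monomials of degree at least $(1-\delta)(p-1)k$.

The points $w_l$, $l\in J_1$, are distinct. The functions that vanish outside them and have degree less than $(1-\delta)(p-1)k$ therefore form a space of dimension at least $n_0-\mu(\delta)$. A space of functions of dimension $d$ takes arbitrary values on some set of $d$ points. So our space contains a polynomial $P$ that is nonzero at $n_0-\mu(\delta)$ or more of the $w_l$.

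By (5), the matrix with entries $P(x_{\mathbf i}+y_{\mathbf j})$ is diagonal, and its rank is at least $(n_0-\mu(\delta))n_0^{t-1}$. On the other hand, each monomial of $P(x+y)$ has degree at most $(1-\delta)(p-1)k/2$ in $x$ or in $y$. Collecting the terms according to this low-degree part writes the matrix as a sum of at most $2\mu((1-\delta)/2)$ matrices of rank at most one. Thus

$$
(n_0-\mu(\delta))\,n_0^{t-1}\le2\mu\Bigl(\frac{1-\delta}2\Bigr).
$$

Let $\gamma_\delta$ be the maximum appearing in (4), and put $A=N^{\gamma_\delta}\ge1$. Then $(n_0-A)n_0^{t-1}\le2A^t$, which forces $n_0\le3A$. Therefore $n\le4tA$. Taking the infimum over $\delta$ completes the proof. □

For $p=3$ and $t=2$, take $\delta=0.1$. The choices $x=0.18$ and $x=0.86$ give $h_3(0.1)<0.488$ and $h_3(0.45)<0.994$. For $p=2$, the function $h_2$ is the binary entropy, and we take $\delta=0.108$. This gives the following bounds.

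COROLLARY 2. *A regular design of resolution at least* VI *has at most $8N^{0.497}$ factors if it has three levels, and at most $8N^{0.496}$ factors if it has four levels.*

By contrast, the vectors $(1,x,x^2)$, $x\in\mathrm{GF}(3^r)$, give three-level designs of resolution at least V with $\sqrt{N/3}$ factors. With two levels, foldover raises resolution V to VI by doubling the run size. With three levels, the same improvement can require multiplying the run size by a positive power of $N$.

The exponent in Theorem 3 is sharp for $L=\mathbb Z_2\times\mathbb Z_2$ and $t=1$, where $\gamma(2,1)=h_2(1/3)$. Kleinberg, Sawin and Speyer (2018) give $2^{(h_2(1/3)-o(1))k}$ triples $(u_i,v_i,w_i)$ in $V_k$ such that $u_i+v_j+w_l=0$ exactly when $i=j=l$. Appending $10$, $01$ and $11$ to the three members of each triple turns them into four-level factors of a design of resolution at least IV. We make no claim of sharpness for $t\ge2$.

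## APPENDIX: PROOFS

PROOF OF LEMMA 1. We first construct a set whose pairwise sums cover almost everything, and then cover what remains.

*Step 1. An almost saturating set.* Let $c\to\infty$, let $q$ be $2^{c-1}$ or $2^{c-2}$, and put $K=\mathrm{GF}(q)$. Let $J=V_c\setminus\{0\}$ and $j=|J|$.

Form $X\subseteq V_c$ by keeping each vector independently with probability $\rho=(q/2^{c-1})^{1/2}$. For $g\in J$, the $2^{c-1}$ pairs of $V_c$ with sum $g$ are disjoint. The number of them contained in $X$ is therefore binomial with mean $q$. By Hoeffding's inequality and a union bound, we can fix $X$ so that

$$
|X|^2=(1+o(1))2^{c+1}q
$$

and each $g\in J$ is the sum of at least $q'=q-\lceil q^{2/3}\rceil$ pairs of $X$. For each $g$, select $q'$ of these pairs and label them with distinct elements of $K$.

For $x\in X$ and $g\in J$, define a linear map $\Pi_{x,g}:K^2\to K^2$ as follows. If $x$ belongs to a selected pair with sum $g$ and label $\kappa$, it sends $(y_1,y_2)$ to $(y_1,\kappa y_1)$. Otherwise it is the identity. Let $\Pi_x$ act on $Y=(K^2)^J$ by $\Pi_{x,g}$ in component $g$.

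Consider a selected pair $\{x,x'\}$ with sum $g$ and label $\kappa$. For $g'\ne g$, either one of $\Pi_{x,g'}$ and $\Pi_{x',g'}$ is onto, or their images are two different lines. Hence the image of the map $(y,y')\mapsto\Pi_xy+\Pi_{x'}y'$ is the hyperplane

$$
Y(g,\kappa)=\{z\in Y:z_g\in K\cdot(1,\kappa)\}.
$$

Its kernel has dimension $4j-(2j-1)=2j+1$ over $K$.

Choose independent, uniformly random $K$-linear maps $R_x:Y\to K^{2j+1}$. The restriction of $(y,y')\mapsto R_xy+R_{x'}y'$ to that kernel is given by a uniformly random square matrix. It is singular with probability at most $q^{-1}+q^{-2}+\dots=1/(q-1)$. Fix the $R_x$ so that it is nonsingular for all but a proportion $1/(q-1)$ of the selected pairs. Put

$$
G_1=V_c\times Y\times K^{2j+1},\qquad
S_1=\{(x,\Pi_xy,R_xy):x\in X,\ y\in Y\}.
$$

Then $|G_1|=2^cq^{4j+1}$ and $|S_1|^2\le|X|^2q^{4j}=(2+o(1))|G_1|$.

For each nonsingular pair, all $q^{4j}$ vectors of $\{g\}\times Y(g,\kappa)\times K^{2j+1}$ are sums of two distinct elements of $S_1$. These sets become disjoint once we discard the vectors with $z_g=0$, a proportion $1/q$ of each. There are $(1-o(1))2^cq$ such sets. So the set $U$ of vectors of $G_1$ that are not sums of two distinct elements of $S_1$ has size $o(|G_1|)$. Note that $0\in U$.

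Also $\dim G_1\equiv c+\log_2q\pmod2$. The two choices of $q$ thus give both parities.

*Step 2. Covering the rest.* Let $E$ be a large field of characteristic two, and choose distinct $\alpha_a\in E$ for $a\in S_1$. Put $w=|U|^{1/2}|E|$. Write $E^2=H_1\oplus H_2$ as a binary space, with $w\le|H_2|<2w$. In $G=G_1\times E^2$, take

$$
S=\{(a,y,\alpha_ay):a\in S_1,\ y\in E\}\cup(U\times H_1)\cup(\{0\}\times H_2).
$$

Two lines of different slopes span $E^2$, so sums from the first part cover $(G_1\setminus U)\times E^2$. The sum of the other two parts is $U\times E^2$. Thus $S\setminus\{0\}$ is saturating. Its size is at most

$$
|S_1||E|+3w\le(1+o(1))\sqrt{2|G|},
$$

and $\dim G$ has the parity of $\dim G_1$. □

PROOF OF THEOREM 1. Put $M=2^r$. Each point of $S$ will be replaced by an affine subspace of an auxiliary space $H$ with $M^2$ elements. A small cap in $H$ will cover what these subspaces miss, and cells will adjust the size.

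*Step 1. The subspaces.* Let $\mathcal L$ be the family of three-element subsets of $S$ with zero sum. Let $K$ be a finite field of characteristic two with $|K|\ge b$. For each $\tau\in\mathcal L$, choose elements $\beta_{a\tau}\in K$, $a\in S$, such that for $a\ne a'$,

$$
\beta_{a\tau}=\beta_{a'\tau}\quad\text{if and only if}\quad a,a'\in\tau.
$$

Choose an odd $l$ with $2b<2^l\le8b$. For large $r$, let $E=\mathrm{GF}(2)(\xi)$ be the field for which $V=K^{\mathcal L}\times E$ has dimension $r$ over $\mathrm{GF}(2)$. We may assume that $E$ has degree at least $2l+8$. We identify $E$ with the subspace $\{0\}\times E$ of $V$.

Let $E_j$ be the span of $1,\xi,\dots,\xi^{j-1}$. Choose distinct nonzero $\alpha_a\in E_l$ for $a\in S$, and define $\Lambda_a:V\to V$ by

$$
\Lambda_a\bigl((v_\tau)_\tau,\ v_0\bigr)=\bigl((\beta_{a\tau}v_\tau)_\tau,\ \alpha_av_0\bigr).
$$

In $H=V\times V$, let

$$
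P_a=\{(\Lambda_av,v):v\in V\},\qquad W=\{0\}\times\xi E_4.
$$

Then $\dim W=4$ and $P_a\cap W=\{0\}$. If $a\ne a'$ and $a+a'\notin S$, then no member of $\mathcal L$ contains both points. In that case $\Lambda_a+\Lambda_{a'}$ is invertible, and so

$$
P_a+P_{a'}=H. \tag{6}
$$

Mark $f$ of the points of $S$. Put $Q_a=P_a+W$ if $a$ is marked and $Q_a=P_a$ otherwise. Let $Q=\bigcup_aQ_a$, and note that $W\subseteq Q$.

*Step 2. A cap in $H$.* We construct a basis $B$ of $W$ and a set $C\subseteq H\setminus Q$ such that:

(a) $B\cup C$ is a cap;

(b) $C+P_a\supseteq H\setminus Q_a$ for each $a\in S$;

(c) $C\cup(C+C)\cup(C+B)\supseteq H\setminus Q$;

(d) $|C|\le160\sqrt b\,M$.

Put $Z_0=E_{l+4}$ and $\theta=\xi^{l+4}$, so that $Z_0\cap\theta Z_0=\{0\}$. Let

$$
Z=Z_0\times\{0,1+\theta\}\subseteq H.
$$

Then $|Z|=2^{l+5}\le256b$, and $H/Z$ has even dimension $2d=2r-l-5$.

The elements $1,\xi,\dots,\xi^4,1+\theta$ are linearly independent. Hence the images in $H/Z$ of $V\times\{0\}$, of $W$ and of the span of $(0,1)$ form a direct sum, with dimensions $r-l-4$, $4$ and $1$. Since $r-l-4\le d-2$, we can choose a basis $e_1,\dots,e_{2d}$ of $H/Z$ such that:

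- $e_1$ is the image of $(0,1)$;
- the span of $e_2,e_4,\dots,e_{2d-4}$ contains the image of $V\times\{0\}$;
- $e_{2d-3},\dots,e_{2d}$ are the images of a basis $w_1,\dots,w_4$ of $W$.

Let $F_j$ be the span of $e_{j+1},e_{j+3},e_{j+5},\dots$, so that $\sum_{j=1}^{2d}|F_j|\le3\cdot2^d$. Define

$$
\overline C=\bigcup_{j=1}^{2d-4}\bigl(e_j+(F_j\setminus\{0\})\bigr),\qquad
B=\{w_1+w_2,\ w_2+w_3,\ w_3+w_4,\ w_1+w_2+w_3\}.
$$

Let $C_0$ consist of the vectors of $H\setminus Q$ whose images lie in $\overline C$.

We first check (a) for $C_0$. The *leading index* of a nonzero vector of $H/Z$ is the least $j$ for which $e_j$ appears in it. Each element of $\overline C$, and the image of each element of $B$, involves indices of both parities. No element of any $F_j$ does.

If three elements of $\overline C$ had zero sum, their least leading index $j$ would occur exactly twice. The third element would then lie in $F_j$, which is impossible. Likewise, a sum of two elements of $\overline C$ that lies in the image of $W$ must lie in some $F_j$, so $C_0+C_0$ misses $B$. Finally, $B$ is a basis of $W$, and $B+B\subseteq Q$ misses $C_0$. Thus $B\cup C_0$ is a cap.

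Next we check (b) for $C_0$. If $u\in V\setminus Z_0$, the images of $(u,1)$ and $(u,\theta)$ both lie in $e_1+(F_1\setminus\{0\})\subseteq\overline C$. Moreover, for every $a'\in S$,

$$
(u,1)\in Q_{a'}\ \Rightarrow\ u\in Z_0,\qquad
(u,\theta)\in Q_{a'}\ \Rightarrow\ u\in\alpha_{a'}\theta+Z_0. \tag{7}
$$

Take a coset of $P_a$ outside $Q_a$. It contains a vector $(u,0)$, and therefore also $(u+\alpha_a,1)$ and $(u+\alpha_a\theta,\theta)$. If $u\notin Z_0$, the first of these lies in $C_0$ by (7). If $u\in Z_0$, the image of the second lies in $\overline C$. By (7) this vector can belong to $Q_{a'}$ only for $a'=a$, which the choice of the coset excludes. So it lies in $C_0$, and (b) holds.

We now show that $C_0+C_0$ misses few vectors. A vector of $H/Z$ with leading index $j\le2d-5$ can be written as

$$
e_j+x+x'=(e_j+x+e_{j+1})+(e_{j+1}+x'),\qquad x\in F_j,\quad x'\in F_{j+1}.
$$

Both summands lie in $\overline C$ unless $x=e_{j+1}$ or $x'=0$. This excludes at most $|F_j|+|F_{j+1}|$ vectors. So, for large $r$, at most $6\cdot2^d+32\le7\cdot2^d$ vectors lie outside $\overline C+\overline C$.

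Each $Q_a$ has at most 16 points with a given second coordinate. A coset of $Z$ therefore contains at most $32b<|Z|/2$ points of $Q$. If two cosets of $Z$ each keep more than half their points, the sum of what remains is a full coset. Hence $C_0+C_0$ is the whole preimage of $\overline C+\overline C$.

Extend $C_0$ to a subset $C$ of $H\setminus Q$ that is maximal subject to (a). Property (b) is preserved. Property (c) follows from maximality and $B+B\subseteq Q$. The added points lie outside $C_0+C_0$, so

$$
|C|\le(3+7)2^d|Z|=10M\sqrt{|Z|}\le160\sqrt b\,M.
$$

This proves (d).

*Step 3. The design.* Let $Y=V_i$ and $M'=2^{r+i}$. Let $h=(h_1,0)\in H$, where $h_1$ has all its $K$-coordinates equal to $1$ and its $E$-coordinate equal to $0$. Every $(u,v)\in h+Q_a$ satisfies

$$
u_\tau=\beta_{a\tau}v_\tau+1\qquad\text{for all }\tau\in\mathcal L. \tag{8}
$$

We regard $W$ and $B$ as subsets of $H\times Y$ with zero $Y$-coordinate. Put $X_a=(h+P_a)\times Y$, a set of $M'$ points.

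For unmarked $a$, let $T_a=X_a$. For marked $a$, choose for each $x\in X_a$ a cell $I_{a,x}\subseteq W$, relative to $B$, that contains $0$. Let $T_a$ be the union of the sets $x+I_{a,x}$, which lie in different cosets of $W$. In both cases $X_a\subseteq T_a\subseteq(h+Q_a)\times Y$. Define

$$
T=\bigl(\{0\}\times(B\cup(C\times Y))\bigr)\cup\bigcup_{a\in S}(\{a\}\times T_a)\ \subseteq\ G\times H\times Y.
$$

To see that $T$ is a cap, suppose that three of its elements have zero sum. There are three possibilities for their $G$-coordinates.

- All are zero. This contradicts (a).
- They form a triple $\tau\in\mathcal L$. The three slopes $\beta_{a\tau}$ are then equal, and adding the equations (8) gives $0=1$.
- They are $a,a,0$. The third element then has its $H$-coordinate in $Q_a$, so it comes from $B$. This contradicts $P_a\cap W=\{0\}$ if $a$ is unmarked, and (3) if $a$ is marked.

We now specify the $fM'$ cells. Let one of them be $I_8$, let $\nu$ of them have size five, where $1\le\nu\le fM'-1$, and let the rest have size four. Then

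$$
|T|=2^i|C|+(b+3f)M'+8+\nu.
$$

By (d), these values include every integer from $(b+3f+160\sqrt b)M'+9$ to $(b+4f)M'$. Since $f\ge160\sqrt b+2$ and $M'\ge9$, we can choose $\nu$ so that $|T|=n$.

Choose each cell of size four or five independently and uniformly among the cells of that size that contain $0$. Fix a marked $a$, a nonzero $z\in P_a\times Y$ and a vector $w\in W$. There are at least $M'/2-1$ disjoint pairs $\{x,x+z\}\subseteq X_a$ that do not carry the cell $I_8$. By Lemma 2(ii), each has $w\in I_{a,x}+I_{a,x+z}$ with probability at least an absolute constant $\eta>0$. For large $r$ and all $i\ge0$, we have $16fM'(1-\eta)^{M'/2-1}<1$. The cells can therefore be fixed so that

$$
T_a+T_a\supseteq(Q_a\times Y)\setminus W\qquad\text{for every marked }a. \tag{9}
$$

For unmarked $a$, we have $T_a+T_a=Q_a\times Y$.

It remains to check that every $(g,v,y)\in G\times H\times Y$ lies in $T\cup(T+T)$.

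- Suppose $g\notin S\cup\{0\}$. Since $S$ is saturating, $g=a+a'$ for some $a,a'\in S$, and $X_a+X_{a'}=H\times Y$ by (6).
- Suppose $g=a\in S$. If $v\notin h+Q_a$, then $(v,y)\in X_a+(C\times Y)$ by (b). Otherwise $(v,y)\in T_a\cup(T_a+B)$, by definition when $a$ is unmarked and by (3) when it is marked.
- Suppose $g=0$. If $v\notin Q$, use (c). If $v\in Q$ and $(v,y)\notin W$, use (9) or the sentence after it. If $(v,y)\in W$, use Lemma 2(i). It applies because we may take one of the size-five cells to be a translate of $I_5$; fixing this cell in advance removes only one further pair from the probability estimate above.

Thus $T$ is a complete cap of size $n$ in a space with $|G|2^{2r+i}$ elements. It contains affine planes, so its resolution is exactly IV. □
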